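\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\kgl}{\mathbf{kgl}}
\newcommand{\HZ}{\mathbf{H}\Z}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\ov}{\overline}

\begin{document}
\title{The injectivity problem for Milnor $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

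\begin{abstract}
We determine the kernel of the map from Milnor $K$-theory to Quillen
$K$-theory for every field. It is killed by $2$, and it is zero if $-1$ is a
sum of two squares. More generally, we prove that the integral motivic
spectral sequence of a field has no differentials after the first one. We also
prove that each $K$-group of a field is a direct sum of motivic cohomology
groups once $2$ is inverted. Nothing needs to be inverted if the field has
positive characteristic or contains $\sqrt{-1}$.
\end{abstract}

\maketitle

\section{Introduction}\label{section:Intro}
Milnor's $K$-theory of a field $F$ is given by generators and relations, and
the product in Quillen's $K$-theory induces a ring homomorphism
\[
\lambda_*: K^M_*(F) \to K_*(F).
\]
The injectivity problem, which is as old as the two theories, asks which
relations hold among symbols in Quillen's $K$-theory apart from Milnor's.
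We solve this problem for all fields and in all degrees.

\subsection{Suslin's theorem}
The map $\lambda_n$ is bijective for $n \le 2$ and injective for $n = 3$
(see \cite[Chapter~VI, \S~4]{Weibel}). It is not injective in general,
because the non-zero symbol $\{-1,-1,-1,-1\}$ dies in $K_4(\Q)$. The basic
result in arbitrary degree comes from the homology of general linear groups
\cite{Suslin1}.

\begin{thm}[Suslin]\label{thm:Suslin}
For an infinite field $F$ and $n \ge 1$, the kernel of $\lambda_n$ is killed
by $(n-1)!$.
\end{thm}

This leaves room for torsion at every prime less than $n$. To our knowledge,
such torsion had not been excluded even for function fields of complex
varieties. For number fields, only the prime $2$ is involved, and the map was
studied by Rognes and Weibel \cite{RW}.

\subsection{The motivic formulation}
The map $\lambda_n$ is an edge map of the motivic spectral sequence of
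Bloch--Lichtenbaum, Friedlander--Suslin \cite{FS} and Levine \cite{Levine}:
\begin{equation}\label{eqn:MSS}
E^{p,q}_2 = H^{p-q}(F, \Z(-q)) \Rightarrow K_{-p-q}(F).
\end{equation}
The injectivity problem is therefore part of the problem of finding the
differentials of \eqref{eqn:MSS}. Two things are known in general. Adams
operations show that the differentials are torsion, with bounds which grow
with the degree \cite{GS}. With coefficients $\Z/\ell^{\nu}$, the norm residue
theorem implies that the spectral sequence degenerates if $\ell$ is odd or
$\sqrt{-1} \in F$. This goes back to work of Kahn and Levine; see \cite{Kahn}
and \cite[Chapter~VI, \S~4]{Weibel}.

These two facts do not determine the integral differentials. For instance, the
map of Eilenberg--MacLane spectra given by $\Z \to \Q/\Z$, $1 \mapsto 1/\ell$,
is zero on homotopy groups with rational and with finite coefficients. The
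result with finite coefficients shows that the elements of $\Ker(\lambda_n)$
are divisible by all powers of $\ell$ in $K^M_n(F)$. But the Milnor $K$-groups
of complex function fields contain many divisible torsion elements, namely the
symbols with a root of unity as an entry.

\subsection{The main results}
For a field $F$ of characteristic zero, let $D_i(F) \subseteq K^M_i(F)$ be the
group of elements whose Galois symbol in $H^i(F, \Z/2)$ is the reduction of a
class in the motivic cohomology group $H^i(F, \Z(i+2))$. We put $D_i(F) = 0$
for $i < 0$.

\begin{thm}\label{thm:Kernel}
Let $F$ be a field and let $n \ge 0$. If $F$ has positive characteristic, then
$\lambda_n$ is injective. If $F$ has characteristic zero, then
\begin{equation}\label{eqn:Kernel}
\Ker\left(K^M_n(F) \to K_n(F)\right) = \{-1,-1,-1\} \cdot D_{n-3}(F).
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item
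The kernel of $\lambda_n$ is killed by $2$.
\item
If $-1$ is a sum of two squares in $F$, then $\lambda_n$ is injective.
\item
If $F$ contains a real closed field, then $\Ker(\lambda_*)$ is the ideal
generated by $\{-1,-1,-1,-1\}$.
\end{enumerate}
\end{thm}

This rests on the following result about the whole spectral sequence.

\begin{thm}\label{thm:Degenerate}
For every field $F$, the differentials $d_r$ of \eqref{eqn:MSS} vanish for
$r \ge 3$. The differential
\[
d_2: H^i(F, \Z(j)) \to H^{i+3}(F, \Z(j+1))
\]
is killed by $2$, and it vanishes unless $j - i \equiv 2 \pmod 4$. It vanishes
in all degrees if $-1$ is a sum of two squares in $F$.
\end{thm}

We can also solve the extension problems in \eqref{eqn:MSS} away from $2$.

\begin{thm}\label{thm:Split}
For every field $F$ and every $n \ge 0$, the motivic filtration on
$K_n(F)[1/2]$ splits, and
\[
K_n(F)[1/2] \simeq \bigoplus_{j=0}^{n} H^{2j-n}(F, \Z(j))[1/2].
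\]
If $F$ has positive characteristic or contains $\sqrt{-1}$, the same holds
without inverting $2$. In this case $K^M_n(F)$ is a direct summand of
$K_n(F)$.
\end{thm}

We do not claim that the splitting is natural in $F$. The group
$K_3(\Q) = \Z/48$, which is an extension of $H^1(\Q, \Z(2)) = \Z/24$ by
$K^M_3(\Q) = \Z/2$, shows that some hypothesis is needed at the prime $2$.

For a regular local ring $A$ containing an infinite field, $K^M_n(A)$ embeds
in the Milnor $K$-group of the fraction field by a theorem of Kerz
\cite{Kerz}. Theorem~\ref{thm:Kernel} thus has the following consequence.

\begin{cor}\label{cor:Local}
Let $A$ be a regular local ring containing an infinite field. Then the kernel
of $K^M_n(A) \to K_n(A)$ is killed by $2$. It is zero if $-1$ is a sum of two
squares in the fraction field of $A$.
\end{cor}

\subsection{Plan of the proofs}
We work with effective $K$-theory, which is recalled in
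\S~\ref{section:Review}. In \S~\ref{section:Lifts}, we lift motivic cohomology
classes with finite coefficients to classes which are fixed by an Adams
operation. The lifts are transfers of products of symbols with cyclotomic
classes, an idea which we take from Kahn \cite{Kahn}. The passage to integral
coefficients is made in \S~\ref{section:Split}. Its main point is that the
Bockstein of an invariant lift of an integral class has bounded order,
independently of the modulus. This proves Theorem~\ref{thm:Split}.

The remaining sections treat the prime $2$ for fields without $\sqrt{-1}$. We
make some computations over $\Q$ in \S~\ref{section:Q}. In
\S~\ref{section:Two}, we descend from $F(\sqrt{-1})$ to $F$ and prove
Theorem~\ref{thm:Degenerate}. Theorem~\ref{thm:Kernel} is proved in
\S~\ref{section:Kernel}.

\section{Review of effective $K$-theory}\label{section:Review}
This section contains the known results on which the proofs depend.

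\subsection{Notation}\label{subsection:Note}
We write $H^{i,j}(F) = H^i(F, \Z(j))$ and call $j-i$ the {\sl coweight} of the
bidegree $(i,j)$. We put $\rho = \{-1\} \in K^M_1(F)$, and $K^M_i(F) = 0$ for
$i < 0$.

Motivic spectra are taken over the prime field and pulled back to its
extensions. For a motivic spectrum $X$, cohomology with coefficients $\Z/n$ is
defined by smashing with the Moore spectrum. There are exact sequences
\begin{equation}\label{eqn:Bockstein}
X^{i,j}(F) \xrightarrow{n} X^{i,j}(F) \xrightarrow{r_n} X^{i,j}(F; \Z/n)
\xrightarrow{\delta_n} X^{i+1,j}(F) \xrightarrow{n} X^{i+1,j}(F).
\end{equation}
For $n \mid n'$, we fix a map from the mod $n'$ to the mod $n$ Moore spectrum
which is the identity on the bottom cell. The resulting reduction map
$w \mapsto \ov{w}$ is natural in $X$ and satisfies
\begin{equation}\label{eqn:Reduction}
\ov{r_{n'}(x)} = r_n(x), \qquad \delta_n(\ov{w}) = (n'/n)\, \delta_{n'}(w).
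\end{equation}

A finite separable extension $E/F$ has a transfer
$\Tr: X^{i,j}(E) \to X^{i,j}(F)$. It is natural in $X$, commutes with base
change and satisfies the projection formula. It gives the usual transfers in
$K$-theory and in motivic cohomology. If $E/F$ is quadratic with involution
$\sigma$, then $\res \circ \Tr = 1 + \sigma$, where $\res$ denotes
restriction. We often omit $\res$ from the notation.

\subsection{The effective $K$-theory spectrum}
Let $\kgl$ be the effective cover of the algebraic $K$-theory spectrum $\KGL$,
and put $M^{i,j}(F) = \kgl^{i,j}(F)$. By \cite{Levine} and Bott periodicity,
there is a cofiber sequence of $\kgl$-modules
\begin{equation}\label{eqn:Triangle}
\Sigma^{2,1}\kgl \xrightarrow{\beta} \kgl \xrightarrow{\pi} \HZ.
\end{equation}
With integral or finite coefficients, it gives exact sequences
\begin{equation}\label{eqn:LES}
H^{i-1,j} \xrightarrow{\partial} M^{i+2,j+1} \xrightarrow{\beta} M^{i,j}
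\xrightarrow{\pi} H^{i,j} \xrightarrow{\partial} M^{i+3,j+1}.
\end{equation}
These form the exact couple of \eqref{eqn:MSS}. Thus $d_2 = \pi\partial$, and a
class $x$ with $\partial x = 0$ is killed by all differentials.

One has $M^{-n,0}(F) = K_n(F)$, and $M^{i,j}(F) = 0$ for $i > j$. Hence
\[
M^{n,n}(F) \simeq H^{n,n}(F) \simeq K^M_n(F),
\]
where the second isomorphism is that of \cite{NS} and \cite{Totaro}. Up to
sign, $\lambda_n$ is the map $\beta^n: M^{n,n}(F) \to M^{-n,0}(F)$. We let
$K^M_*(F)$ act on the right, so that the maps in \eqref{eqn:Bockstein} and
\eqref{eqn:LES} are $K^M_*(F)$-linear. Since $M^{0,0}(F) = \Z$, the projection
formula shows that $\Tr \circ \res$ is multiplication by $[E:F]$ on
$M^{i,j}(F)$.

\subsection{Adams operations}\label{subsection:Adams}
For an integer $a \ge 2$, the stable Adams operation on $\KGL[1/a]$ preserves
the unit and multiplies the Bott element by $a$ (see \cite[\S~5]{Riou}). Since
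the slice filtration is functorial, it induces an endomorphism
$\psi = \psi^a$ of $\kgl[1/a]$ such that $(a\psi, \psi, 1)$ is an endomorphism
of \eqref{eqn:Triangle}. That is,
\begin{equation}\label{eqn:Adams}
\psi\beta = a\beta\psi, \qquad \pi\psi = \pi, \qquad
a\psi\partial = \partial.
\end{equation}
The operations for different values of $a$ commute rationally. As $\psi$ is a
map of spectra, it commutes with $r_n$, $\delta_n$, reductions and transfers.
It also commutes with multiplication by symbols, because these come from the
sphere spectrum. We call a class {\sl invariant} if it is fixed by $\psi$.

The next lemma is the usual application of Adams operations, as in \cite{GS}.
Put $P_k(T) = \prod_{s=1}^{k}(a^s - T)$.

\begin{lem}\label{lem:Bound}
Let $k \ge 0$. After inverting $a$, the following hold in coweight $k$.
\begin{enumerate}
\item
$P_k(\psi)$ vanishes on $\Ker(\pi)$, and $(1 - \psi)P_k(\psi)$ vanishes on
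$M^{i,i+k}(F)$.
\item
Every invariant element of $\Ker(\pi)$ is killed by $P_k(1)$.
\item
The image of $\pi$ contains $P_k(1) H^{i,i+k}(F)$.
\end{enumerate}
\end{lem}
\begin{proof}
The second claim of (1) follows from the first, since $1 - \psi$ takes values
in $\Ker(\pi)$. For $k = 0$, the kernel of $\pi$ is zero. For $k > 0$, it is
the image under $\beta$ of a group of coweight $k-1$, on which
\[
P_k(\psi)\beta = a^k \beta (1-\psi)P_{k-1}(\psi) = 0
\]
by induction. This gives (1), and (2) follows.

If $k < 2$, then $\partial = 0$. Otherwise, $\partial x$ has coweight $k-2$
and satisfies $\psi(\partial x) = a^{-1}\partial x$. By (1), it is killed by
$\prod_{s=1}^{k-1}(a^s - 1)$, which divides $P_k(1)$. This gives (3).
\end{proof}

\subsection{Motivic cohomology of fields}\label{subsection:Known}
We use the following results.
\begin{enumerate}
\item[(A)]
(Voevodsky and Rost \cite{Voev1}, \cite{Voev2}.) If $n$ is invertible in $F$
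and $i \le j$, $j \ge 0$, then
$H^{i,j}(F; \Z/n) \simeq H^i(F, \mu_n^{\otimes j})$. In particular,
$K^M_i(F)/n \simeq H^i(F, \mu_n^{\otimes i})$. For a prime $\ell$ invertible in
$F$,
\[
H^i_{\et}(F, \Z_{(\ell)}(i)) \simeq K^M_i(F) \otimes \Z_{(\ell)}, \qquad
H^{i+1}_{\et}(F, \Z_{(\ell)}(i)) = 0.
\]
\item[(B)]
(Geisser and Levine \cite{GL}.) If $F$ has characteristic $\ell > 0$, then
$H^{i,j}(F; \Z/\ell^{\nu}) = 0$ for $i \neq j$.
\item[(C)]
If $K$ is a finite field, then $H^{i,j}(K) = 0$ for $i \ge 2$. If $K$ is a
number field with $r_1$ real places and $3 \le i \le j$, then
\[
H^{i,j}(K) \simeq H^{i-1}(\R, \Q/\Z(j))^{r_1}.
\]
This group is $(\Z/2)^{r_1}$ for $j-i$ even and is zero for $j-i$ odd. These
facts follow from (A), (B) and the theorems of Quillen, Borel, Tate and
Soul\'e; see \cite{Soule}, \cite{RW} and
\cite[Chapter~VI, \S\S~8--9]{Weibel}.
\item[(D)]
(Suslin \cite{Suslin2}.) The natural maps $K(\R) \to ko$ and $K(\C) \to ku$ are
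equivalences after $2$-completion.
\end{enumerate}

In characteristic zero, let $\tau$ be the generator of $H^{0,1}(F; \Z/2)$. By
(A), each element of $H^{i,i+k}(F; \Z/2)$ with $k \ge 0$ has the form
$\tau^k m$, where $m \in K^M_i(F)$ is unique modulo $2$. Since these groups
vanish for $i < 0$, it follows from \eqref{eqn:LES} that
\begin{equation}\label{eqn:Low}
\beta^j: M^{i,j}(F; \Z/2) \to K_{2j-i}(F; \Z/2) \quad
\text{is injective for } i \le 2.
\end{equation}

\section{Invariant lifts with finite coefficients}\label{section:Lifts}
We treat the odd primes and the prime $2$ in parallel. Let $(\Lambda, a)$ be
one of the pairs
\[
(\Z[1/2],\ 2), \qquad (\Z_{(2)},\ 3),
\]
and let $\psi = \psi^a$. In this section and the next, the groups $M^{i,j}$
and $H^{i,j}$ are tensored with $\Lambda$ unless we say otherwise.

\begin{defn}\label{defn:Admissible}
A {\sl modulus} is a positive integer none of whose prime factors is
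invertible in $\Lambda$. If $\Lambda = \Z[1/2]$, every field is called
{\sl admissible}. If $\Lambda = \Z_{(2)}$, a field is called admissible if it
has positive characteristic or contains $\sqrt{-1}$.
\end{defn}

\subsection{Generators of Galois cohomology}
The following lemma is a form of Kahn's description of twisted Galois
cohomology by transfers of symbols (compare \cite{Kahn}). We give a proof by
means of the resolutions of \cite{CTS}.

\begin{lem}\label{lem:Generate}
Let $n$ be a power of a prime $\ell$ which is invertible in $F$, and suppose
that the extension $F(\mu_n)/F$ is cyclic. For $k \ge 0$, the group
$H^{i,i+k}(F; \Z/n)$ is generated by the classes
\[
\Tr_{E/F}(c\, m), \qquad F \subseteq E \subseteq F(\mu_n), \quad
c \in H^{0,k}(E; \Z/n), \quad m \in K^M_i(E).
\]
\end{lem}
\begin{proof}
We may assume that $i \ge 0$. Put $G = \Gal(F(\mu_n)/F)$ and
$A = \mu_n^{\otimes k}$. Let $P$ be the direct sum of one copy of $\Z[G/G']$
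for each subgroup $G' \subseteq G$ and each element $c \in A^{G'}$. The elements
$c$ define an exact sequence of $G$-modules
\[
0 \to Q \to P \to A \to 0
\]
such that $P^{G'} \to A^{G'}$ is surjective for all $G'$. As
$H^1(G', P) = 0$, we get $H^1(G', Q) = 0$ for all $G'$. By the theorem of Endo
and Miyata \cite{EM} (see also \cite[\S~1]{CTS}), a lattice with this property
over a cyclic group is a direct summand of a permutation lattice. Shapiro's
lemma and (A) now give $H^{i+1}_{\et}(F, Q \otimes \Z_{(\ell)}(i)) = 0$. Hence
\[
H^i_{\et}(F, P \otimes \Z_{(\ell)}(i)) \to
H^i(F, A \otimes \mu_n^{\otimes i}) = H^{i,i+k}(F; \Z/n)
\]
is surjective. If $E$ is the fixed field of $G'$, the summand of the source
indexed by $(G', c)$ is $K^M_i(E) \otimes \Z_{(\ell)}$, and the map on this
summand is $m \mapsto \Tr_{E/F}(c\, m)$.
\end{proof}

\begin{cor}\label{cor:Generate}
Let $F$ be admissible, let $n$ be a modulus which is a prime power, and let
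$k \ge 1$. Every element of $H^{i,i+k}(F; \Z/n)$ is a finite sum
\begin{equation}\label{eqn:Generate}
\sum_{\alpha} \Tr_{E_{\alpha}/F}(c_{\alpha} m_{\alpha}),
\end{equation}
where $E_{\alpha}/F$ is finite and separable,
$m_{\alpha} \in K^M_i(E_{\alpha})$ and
$c_{\alpha} \in H^{0,k}(K_{\alpha}; \Z/n)$. Here $K_{\alpha}$ is an admissible
subfield of $E_{\alpha}$ which is finite over the prime field.
\end{cor}
\begin{proof}
If $n$ is a power of the characteristic, the group is zero by (B). Otherwise,
let $K_0 \subseteq F$ be $\Q(\sqrt{-1})$ if $\Lambda = \Z_{(2)}$ and $F$ has
characteristic zero, and let it be the prime field in the other cases. Then
$K_0(\mu_n)/K_0$ is cyclic, and so is $F(\mu_n)/F$. For an intermediate field
$E$ of the latter extension, put $K = E \cap K_0(\mu_n)$. This field is
admissible, and $\Gal(F(\mu_n)/E) \simeq \Gal(K_0(\mu_n)/K)$. Thus
$H^{0,k}(K; \Z/n) = H^{0,k}(E; \Z/n)$, and Lemma~\ref{lem:Generate} applies.
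\end{proof}

\subsection{Lifting the constants}
Let $K$ be an admissible field which is finite over the prime field. By (C),
we have $H^{i,j}(K) = 0$ for $i \ge 3$. Induction on the coweight in
\eqref{eqn:LES} gives
\begin{equation}\label{eqn:Constants}
M^{i,j}(K) = 0 \ \text{ for } i \ge 3, \qquad
\pi: M^{i,j}(K) \xrightarrow{\simeq} H^{i,j}(K) \ \text{ for } i = 1, 2.
\end{equation}
In particular, all elements of $M^{1,j}(K)$ and $M^{2,j}(K)$ are invariant.

\begin{lem}\label{lem:Constants}
Let $K$ be as above, let $n$ be a modulus and let $k \ge 1$. Every
$c \in H^{0,k}(K; \Z/n)$ has an invariant lift to $M^{0,k}(K; \Z/n)$.
\end{lem}
\begin{proof}
By \eqref{eqn:Constants}, the group $M^{3,k+1}(K; \Z/n)$ is zero, and
$r_n$ maps $M^{2,k+1}(K)$ onto $M^{2,k+1}(K; \Z/n)$. So $c$ has a lift $w$,
and
\[
(\psi - 1)w = \beta r_n(h) \quad \text{for some } h \in M^{2,k+1}(K).
\]
For every $h' \in M^{2,k+1}(K)$, we have $(\psi - 1)\beta h' = (a-1)\beta h'$.
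It is therefore enough to show that $h$ is divisible by $a - 1$. This is clear
if $a = 2$. It is also clear if $K$ is finite, for then $h = 0$. We are left
with the case where $a = 3$, $n$ is even, and $K$ is a number field containing
$\sqrt{-1}$.

We first construct an invariant lift of $\tau^k$. The unit $\sqrt{-1}$ defines
a class $[\sqrt{-1}]$ of bidegree $(1,1)$ in the cohomology theory represented
by the sphere spectrum. Since $-1$ is a square, the Milnor--Witt relations
\cite[Chapter~3]{Morel} give $4[\sqrt{-1}] = [1] = 0$. Hence
$[\sqrt{-1}] = \delta_4(\theta)$ for a class $\theta$ of bidegree $(0,1)$, whose
image in $H^{0,1}(K; \Z/4) = \mu_4$ is a generator. The mod $4$ Moore spectrum
has a unital multiplication \cite{Oka}, so we can form $\theta^k$, with any
bracketing. Its image $w_0$ in $M^{0,k}(K; \Z/2)$ lifts $\tau^k$. It is
invariant because it comes from the sphere spectrum.

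The reduction of $w$ modulo $2$ has the form
$\ov{w} = \epsilon w_0 + \beta r_2(h')$ with $\epsilon \in \{0,1\}$ and
$h' \in M^{2,k+1}(K)$. It follows that
\[
\beta r_2(h) = (\psi - 1)\ov{w} = \beta r_2(2h') = 0.
\]
Now \eqref{eqn:Low} gives $r_2(h) = 0$, so $h$ is divisible by $2$.
\end{proof}

\begin{prop}\label{prop:Lifts}
Let $F$ be admissible, let $n$ be a modulus and let $k \ge 1$. Every element
of $H^{i,i+k}(F; \Z/n)$ has an invariant lift to $M^{i,i+k}(F; \Z/n)$.
\end{prop}
\begin{proof}
We may assume that $n$ is a prime power. Write the element in the form
\eqref{eqn:Generate}, and choose invariant lifts $w_{\alpha}$ of the
$c_{\alpha}$ by Lemma~\ref{lem:Constants}. Then
$\sum_{\alpha} \Tr_{E_{\alpha}/F}(w_{\alpha} m_{\alpha})$ is an invariant lift.
\end{proof}

\section{The splitting theorem}\label{section:Split}
We now pass from finite to integral coefficients. Let $N_k$ be the unique
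modulus with $N_k \Lambda = P_k(1)\Lambda$. Note that $N_{k-1}$ divides $N_k$.

\begin{thm}\label{thm:Section}
Let $F$ be admissible. In every bidegree, the homomorphism
$\pi: M^{i,j}(F) \to H^{i,j}(F)$ has an additive section whose values are
invariant.
\end{thm}
\begin{proof}
The map $\pi$ is bijective for $j \le i$, so assume that $k = j - i \ge 1$. Put
$M = M^{i,j}(F)$, $H = H^{i,j}(F)$, $A = \Ker(\pi: M \to H)$ and $N = N_k$. Let
$M^{\psi}$ and $A^{\psi}$ denote the subgroups of invariant elements.

\smallskip
{\sl Step 1. If $n$ is a modulus, every $x \in H$ with $nx = 0$ lifts to an
element of $M^{\psi}$ which is killed by $n$.}
Write $x = \delta_n(y)$ with $y \in H^{i-1,j}(F; \Z/n)$. If $w$ is an invariant
lift of $y$, as provided by Proposition~\ref{prop:Lifts}, then $\delta_n(w)$
has the required properties.

\smallskip
{\sl Step 2. For every $x \in H$, there is $z \in M$ such that
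$\pi(z) - x \in NH$ and $(\psi - 1)z \in NM$.}
Let $w \in M^{i,j}(F; \Z/N^2)$ be an invariant lift of $r_{N^2}(x)$. The class
$\delta_{N^2}(w)$ is invariant and has coweight $k-1$. It lies in the kernel of
$\pi$, since $\delta_{N^2}r_{N^2}(x) = 0$. By Lemma~\ref{lem:Bound}(2), it is
killed by $N$. If $\ov{w}$ is the reduction of $w$ modulo $N$, then
\eqref{eqn:Reduction} gives
\[
\delta_N(\ov{w}) = N\delta_{N^2}(w) = 0.
\]
Hence $\ov{w} = r_N(z)$ for some $z \in M$. As $\ov{w}$ is an invariant lift of
$r_N(x)$, both $\pi(z) - x$ and $(\psi - 1)z$ are killed by $r_N$.

\smallskip
{\sl Step 3. The map $M^{\psi} \to H$ is surjective.}
Step~2 and Lemma~\ref{lem:Bound}(3) show that $\pi(M) = H$. By
Lemma~\ref{lem:Bound}(1), the operator $P_k(\psi)$ maps $M$ into $M^{\psi}$.
Since $\pi P_k(\psi) = P_k(1)\pi$, we obtain $NH \subseteq \pi(M^{\psi})$.

Let $x$ and $z$ be as in Step~2, and write $(\psi - 1)z = Ny$. Then
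$N\pi(y) = 0$. By Step~1, there is $y_0 \in M$ with $Ny_0 = 0$ and
$\pi(y_0) = \pi(y)$. Thus
\[
(\psi - 1)z = N(y - y_0) \in NA.
\]
On the other hand, $P_k(\psi)$ vanishes on $A$ and $P_k(T) - P_k(1)$ is
divisible by $T-1$. Hence $NA \subseteq (\psi - 1)A$. After changing $z$ by an
element of $A$, we may therefore assume that $z$ is invariant. Then
$x \in \pi(z) + NH \subseteq \pi(M^{\psi})$.

\smallskip
{\sl Step 4.} We now have an exact sequence
\[
0 \to A^{\psi} \to M^{\psi} \to H \to 0.
\]
By Step~1, each torsion element of $H$ lifts to an element of the same order.
This means that $A^{\psi}$ is a pure subgroup of $M^{\psi}$. It is killed by
$N$, by Lemma~\ref{lem:Bound}(2). A pure subgroup of bounded exponent in an
abelian group is a direct summand \cite[Theorem~7]{Kaplansky}, so the sequence
splits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Split}]
In this proof, $M^{i,j}$ and $H^{i,j}$ have integral coefficients. By
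Theorem~\ref{thm:Section} with $\Lambda = \Z[1/2]$, the sequences
\begin{equation}\label{eqn:Short}
0 \to M^{i+2,j+1}(F) \xrightarrow{\beta} M^{i,j}(F) \xrightarrow{\pi}
H^{i,j}(F) \to 0
\end{equation}
are split exact after inverting $2$, for every field $F$.

Suppose that $F$ has positive characteristic or contains $\sqrt{-1}$. Then
$\pi$ has a $\psi^2$-invariant section over $\Z[1/2]$ and a $\psi^3$-invariant
section over $\Z_{(2)}$. Rationally, the invariants of either operation map
isomorphically onto $H^{i,j}(F) \otimes \Q$, by Lemma~\ref{lem:Bound}(2). The
operation $\psi^3$ preserves the rational invariants of $\psi^2$, and it acts
trivially on them because $\pi\psi^3 = \pi$. So the two sections agree over
$\Q$. For every abelian group $B$, the sequence
\[
0 \to B \to B[1/2] \oplus (B \otimes \Z_{(2)}) \to B \otimes \Q \to 0
\]
is exact. Hence the two sections glue, and \eqref{eqn:Short} is split exact
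over $\Z$.

To finish, start with $K_n(F) = M^{-n,0}(F)$ and apply \eqref{eqn:Short} in the
bidegrees $(2j-n, j)$ for $0 \le j \le n$.
\end{proof}

\section{Effective $K$-theory of the rational numbers}\label{section:Q}
In this section and the next, $(\Lambda, a) = (\Z_{(2)}, 3)$ and all groups are
localized at $2$. The computations of this section concern only $\Q$ and $\R$.
They are close to those of Rognes and Weibel \cite{RW}, and they reflect the
fact that the first differential modulo $2$ is a Milnor operation (see
\cite{RoO}). We prove them in the form that we need.

For $k \ge 1$, put $e_k = \delta_2(\tau^k) \in H^{1,k}(\Q)$. The Galois group
acts on $\mu_4^{\otimes k}$ through the $k$-th power of the character $\rho$.
Hence
\begin{equation}\label{eqn:e}
r_2(e_k) = \tau^{k-1}\rho \quad \text{for $k$ odd}.
\end{equation}
No power of $\rho$ vanishes modulo $2$ over $\Q$. So (C) shows that for
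$i \ge 3$ and $k \ge 0$ even, $H^{i,i+k}(\Q) \simeq \Z/2$ is generated by
$e_{k+1}\rho^{i-1}$. For $i \ge 3$ and $k$ odd, this group is zero.

\begin{lem}\label{lem:Q}
\begin{enumerate}
\item
Let $i \ge 3$. Then $\pi: M^{i,i+k}(\Q) \to H^{i,i+k}(\Q)$ is injective, and
$M^{i,i+k}(\Q) = 0$ unless $k \equiv 0 \pmod 4$.
\item
If $k \ge 2$ and $k \equiv 2 \pmod 4$, then $\partial(e_{k+1})\rho^s \neq 0$
for all $s \ge 0$.
\item
If $k \ge 1$ and $k \equiv 1 \pmod 4$, there is $\eta_k \in M^{1,k}(\Q)$ with
$2\eta_k = 0$ and $\pi(\eta_k) = e_k$. For $i \ge 3$, the group
$M^{i,i+k-1}(\Q)$ is generated by $\eta_k\rho^{i-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that $\partial(e_{k+1}) \neq 0$ if $k \equiv 2 \pmod 4$.
Otherwise $e_{k+1} = \pi(z)$ for some $z \in M^{1,k+1}(\Q)$. By \eqref{eqn:e},
the class $r_2(z)$ is non-zero over $\R$. By \eqref{eqn:Low} and (D), it gives
a non-zero element of $\pi_{2k+1}(ko; \Z/2)$. But this group is zero, since
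$2k+1 \equiv 5 \pmod 8$.

Multiplication by $\rho$ is injective on $H^{i,j}(\Q)$ for $i \ge 3$. Hence (2)
holds for a given $k$ as soon as (1) holds in coweight $k-2$.

We prove (1) by induction on $k$, the case $k < 0$ being trivial. Consider the
exact sequence
\[
M^{i+2,i+k+1}(\Q) \xrightarrow{\beta} M^{i,i+k}(\Q) \xrightarrow{\pi}
H^{i,i+k}(\Q).
\]
The first term has coweight $k-1$, so it vanishes unless
$k \equiv 1 \pmod 4$. In that case it has order at most $2$. It then contains
the element $\partial(e_{k+2}\rho^{i-2})$, which is non-zero by (2) for $k+1$
and is killed by $\beta$. So $\pi$ is injective in all cases. If $k$ is odd,
the last term is zero. If $k \equiv 2 \pmod 4$, its generator
$e_{k+1}\rho^{i-1}$ is not in the image of $\pi$, by (2). This proves (1) and
(2).

Let $k \equiv 1 \pmod 4$. By (1), the groups $M^{3,k+1}(\Q)$ and
$M^{4,k+1}(\Q)$ vanish, and hence so does $M^{3,k+1}(\Q; \Z/2)$. Thus $\tau^k$
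lifts to some $w \in M^{0,k}(\Q; \Z/2)$, and we take $\eta_k = \delta_2(w)$.
The last assertion follows from (1).
\end{proof}

For each $k \ge 1$, fix a lift $w_k \in M^{0,k}(\Q(\sqrt{-1}); \Z/2)$ of
$\tau^k$. Its transfer to $\Q$ is a lift of $2\tau^k = 0$. We can therefore
write
\begin{equation}\label{eqn:gamma}
\Tr(w_k) = \beta(y_k), \qquad y_k \in M^{2,k+1}(\Q; \Z/2),
\end{equation}
and we put $\gamma_k = \delta_2(y_k) \in M^{3,k+1}(\Q)$.

\begin{lem}\label{lem:gamma}
In $K^M_*(\Q)$, one has $\partial(e_3) = \rho^4$ and $\gamma_2 = \rho^3$.
\end{lem}
\begin{proof}
The groups $K^M_3(\Q)$ and $K^M_4(\Q)$ have order $2$, so it suffices to show
that the two elements are non-zero. For $\partial(e_3)$, this is
Lemma~\ref{lem:Q}(2).

Suppose that $\gamma_2 = 0$. Then $y_2$ is the reduction of an integral class,
and so is $\Tr(w_2)$. The group $K_4(\Q)$ is torsion by the theorems of Borel
and Quillen, while $\pi_4(ko) = \Z$. Hence $\Tr(w_2)$ maps to zero in
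$\pi_4(ko; \Z/2)$.

On the other hand, \eqref{eqn:Low} and (D) show that $w_2$ maps to the non-zero
element of $\pi_4(ku; \Z/2)$. The transfer corresponds to realification, and
$\pi_4(ku) \to \pi_4(ko)$ is an isomorphism. So the image of $\Tr(w_2)$ is the
reduction of a generator of $\pi_4(ko)$. This is a contradiction.
\end{proof}

\section{Degeneration at the prime two}\label{section:Two}
In order to descend from $F(\sqrt{-1})$ to $F$, we need more precise
information about integral lifts modulo $2$ and modulo $4$.

\subsection{Fields containing $\sqrt{-1}$}
Let $K$ be a number field containing $\sqrt{-1}$, let $n$ be a power of $2$ and
let $k \ge 1$. For $c \in H^{0,k}(K; \Z/n)$, let $b(c) \in M^{1,k}(K)$ be the
unique lift of $\delta_n(c)$; see \eqref{eqn:Constants}. This class is
invariant and is killed by $n$. By uniqueness, $b$ is additive and commutes
with embeddings of fields. If $\ov{c}$ is the reduction of $c$ modulo a divisor
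$s$ of $n$, then $b(\ov{c}) = (n/s)\, b(c)$ by \eqref{eqn:Reduction}.

Let $c_4 = (\sqrt{-1})^{\otimes k}$ be the generator of
$H^{0,k}(\Q(\sqrt{-1}); \Z/4)$, and let $c_2 = \tau^k$ be its reduction.

\begin{lem}\label{lem:Integral}
Let $E$ be an extension of $\Q(\sqrt{-1})$ and let $s \in \{2,4\}$. Suppose
that $x \in H^{i,i+k}(E)$ and $m \in K^M_i(E)$ satisfy $r_s(x) = c_s m$. Then
$b(c_s)\, m = 0$ in $M^{i+1,i+k}(E)$.
\end{l em}
\begin{proof}
Put $N = N_k$. By Corollary~\ref{cor:Generate}, we can write
\[
r_{sN}(x) = \sum_{\alpha} \Tr_{E_{\alpha}/E}(c_{\alpha} m_{\alpha}).
\]
The class $u = \sum_{\alpha} \Tr_{E_{\alpha}/E}(b(c_{\alpha})m_{\alpha})$ is
invariant, and $\pi(u) = \delta_{sN}r_{sN}(x) = 0$. Hence $Nu = 0$ by
Lemma~\ref{lem:Bound}(2).

The reduction of $c_{\alpha}$ modulo $s$ equals $n_{\alpha}c_s$ for some integer
$n_{\alpha}$, so that $Nb(c_{\alpha}) = n_{\alpha}b(c_s)$. Put
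$m' = \sum_{\alpha} n_{\alpha}\Tr_{E_{\alpha}/E}(m_{\alpha})$. The projection
formula gives
\[
b(c_s)\, m' = Nu = 0, \qquad c_s m' = r_s(x).
\]
By (A), the second equation implies that $m' \equiv m$ modulo $s$. As $b(c_s)$
is killed by $s$, the lemma follows.
\end{proof}

\subsection{The boundary map}
For the next two propositions, $F$ is a field of characteristic zero which does
not contain $\sqrt{-1}$. We put $E = F(\sqrt{-1})$ and write $\sigma$ for the
involution of $E/F$. We begin with a standard fact about spectra.

\begin{lem}\label{lem:Chase}
Let $A \xrightarrow{\beta} B \xrightarrow{\pi} C \xrightarrow{\partial}
\Sigma A$ be a cofiber sequence of spectra. Let $z \in \pi_d(B)$ and
$y \in \pi_d(A/2)$ satisfy $r_2(z) = \beta(y)$. Then there is $x' \in \pi_d(C)$
such that $2x' = \pi(z)$ and $\partial x' = \delta_2(y)$.
\end{lem}
\begin{proof}
Let $V$ be the homotopy pushout of $A \xleftarrow{2} A \xrightarrow{\beta} B$.
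It has quotients $V/B \simeq A/2$ and $V/A \simeq C$. Let $f: V \to B$ be the map
which is $\beta$ on $A$ and $2$ on $B$. It extends to a map from the cofiber
sequence $B \to V \to A/2$ to the cofiber sequence
$B \xrightarrow{2} B \to B/2$, which is the identity on the first term and
$\beta$ on the third. Thus $V$ is the homotopy pullback of $B$ and $A/2$ over
$B/2$. In particular, $(z,y)$ comes from a class $v \in \pi_d(V)$.

Let $x'$ be the image of $v$ in $\pi_d(C)$. The map $V/A \to B/A$ induced by $f$
is multiplication by $2$ on $C$, so $2x' = \pi(z)$. The Mayer--Vietoris boundary
$V \to \Sigma A$ factors through $\partial$ and, up to sign, through
$\delta_2$. Hence $\partial x' = \pm\delta_2(y) = \delta_2(y)$.
\end{proof}

\begin{prop}\label{prop:Boundary}
Let $k \ge 1$, let $x \in H^{i,i+k}(F)$, and write $r_2(x) = \tau^k m$ with
$m \in K^M_i(F)$. Then there is $m_1 \in K^M_{i-1}(F)$ such that
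\begin{equation}\label{eqn:Boundary}
\partial x = \gamma_k m + \partial(e_{k+1})m_1.
\end{equation}
In particular, $\partial x = 0$ unless $k \equiv 2 \pmod 4$. In that case,
$\partial x$ lies in $\eta_{k-1}\rho^2 K^M_i(F)$.
\end{prop}
\begin{proof}
We have $\delta_2(w_k) = b(c_2)$. Lemma~\ref{lem:Integral}, applied to
$\res(x)$, gives $\delta_2(w_k m) = 0$ over $E$. Hence $w_k m = r_2(z')$ for
some $z' \in M^{i,i+k}(E)$, and $\pi(z') \equiv \res(x)$ modulo $2$. Over $E$,
the map $\pi$ is surjective by Theorem~\ref{thm:Section}. After adding an
element of $2M^{i,i+k}(E)$ to $z'$, we may thus assume that
$\pi(z') = \res(x)$.

Put $z = \Tr_{E/F}(z')$. The projection formula and \eqref{eqn:gamma} give
\[
\pi(z) = 2x, \qquad r_2(z) = \Tr(w_k)\, m = \beta(y_k m).
\]
By Lemma~\ref{lem:Chase}, there is $x' \in H^{i,i+k}(F)$ with $2x' = 2x$ and
$\partial x' = \gamma_k m$. Since $x - x'$ is killed by $2$, it equals
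$\delta_2(\tau^{k+1}m_1) = e_{k+1}m_1$ for some $m_1 \in K^M_{i-1}(F)$. This
proves \eqref{eqn:Boundary}.

The classes $\gamma_k \in M^{3,k+1}(\Q)$ and
$\partial(e_{k+1}) \in M^{4,k+2}(\Q)$ have coweight $k-2$. The remaining
assertions follow from parts (1) and (3) of Lemma~\ref{lem:Q}.
\end{proof}

\subsection{Vanishing of the higher differentials}
It remains to see that the classes $\eta_k m$ are detected in motivic
cohomology.

\begin{prop}\label{prop:Detect}
Let $k \ge 1$ with $k \equiv 1 \pmod 4$, and let $m \in K^M_i(F)$. If
$\pi(\eta_k m) = 0$, then $\eta_k m = 0$.
\end{prop}
\begin{proof}
The hypothesis says that $\delta_2(\tau^k m) = 0$. So there is
$t \in H^{i,i+k}(F)$ with $r_2(t) = \tau^k m$.

We apply Lemma~\ref{lem:Generate} with $n = 4$, for which $F(\mu_n) = E$. Since
$k$ is odd, we have $\sigma(c_4) = -c_4$. Thus $H^{0,k}(F; \Z/4)$ is generated
by the element $c'$ with $\res(c') = 2c_4$. We get
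\[
r_4(t) = \Tr_{E/F}(c_4 v) + c' m_0, \qquad v \in K^M_i(E), \quad
m_0 \in K^M_i(F).
\]
Reducing this equation modulo $2$, we find that
\begin{equation}\label{eqn:Norm}
m \equiv \Tr_{E/F}(v) \pmod 2.
\end{equation}
Restricting it to $E$, we find that
$r_4(\res(t)) = c_4(v - \sigma v + 2m_0)$. Put $b = b(c_4)$.
Lemma~\ref{lem:Integral} now gives
\begin{equation}\label{eqn:Four}
b\,(v - \sigma v + 2m_0) = 0.
\end{equation}

We have $\sigma(b) = -b$. We also have $2b = b(c_2) = \res(\eta_k)$, because
$\res(\eta_k)$ is a lift of $\delta_2(\tau^k)$ to $M^{1,k}(\Q(\sqrt{-1}))$.
Consider the class
\[
u = \Tr_{E/F}(bv) + \eta_k m_0 \in M^{i+1,i+k}(F).
\]
Its restriction to $E$ is the left side of \eqref{eqn:Four}, which is zero.
Hence $2u = \Tr(\res(u)) = 0$. Using $2\eta_k = 0$, the projection formula and
\eqref{eqn:Norm}, we conclude that
\[
0 = 2u = \Tr_{E/F}(\res(\eta_k)\, v) = \eta_k \Tr_{E/F}(v) = \eta_k m.
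\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Degenerate}]
We return to integral coefficients and let $F$ be any field. By
Theorem~\ref{thm:Section}, $\partial$ vanishes after inverting $2$. So its image
consists of $2$-primary torsion, and all assertions can be checked after
localizing at $2$. If $F$ has positive characteristic or contains $\sqrt{-1}$,
then $\partial = 0$ by the same theorem. Assume that this is not the case.

In coweight $k \le 0$, the target of $\partial$ is zero. In coweight $k \ge 1$,
Proposition~\ref{prop:Boundary} shows that $\partial x = 0$ unless
$k \equiv 2 \pmod 4$. In that case $\partial x = \eta_{k-1}\rho^2 m$ for some
$m \in K^M_*(F)$. This class is killed by $2$. If $-1$ is a sum of two squares,
the quaternion algebra $(-1,-1)$ is split, so $\rho^2 \in 2K^M_2(F)$ and the
class is zero.

Finally, Proposition~\ref{prop:Detect} shows that
\begin{equation}\label{eqn:Detect}
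\pi(\partial x) = 0 \quad \Longrightarrow \quad \partial x = 0.
\end{equation}
Thus a class killed by $d_2$ is killed by all differentials.
\end{proof}

\section{The kernel of the map to Quillen $K$-theory}\label{section:Kernel}
All groups in this section have integral coefficients. For the last part of
Theorem~\ref{thm:Kernel}, we use the following result of Colliot-Th\'el\`ene
and Schreieder \cite[Corollary~1.5]{CTSch}. If $X$ is smooth and
quasi-projective over a separably closed field in which the prime $\ell$ is
invertible, then $H^i(X, \Z(j)) \otimes \Q_{\ell}/\Z_{\ell} = 0$ for $i < j$.
By passing to a filtered colimit, the same vanishing holds for every field
containing $\ov{\Q}$.

\begin{lem}\label{lem:Real}
Suppose that $F$ contains a real closed field and does not contain
$\sqrt{-1}$. Then $D_i(F) = \rho K^M_{i-1}(F) + 2K^M_i(F)$ for all $i$.
\end{lem}
\begin{proof}
The right side is contained in the left side by \eqref{eqn:e} with $k = 3$. For
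the converse, put $B = H^{i,i+2}(F)$ and $E = F(\sqrt{-1})$. As $E$ contains
$\ov{\Q}$, we have $H^{i,i+2}(E) \otimes \Q_2/\Z_2 = 0$. The transfer shows that
the divisible group $B \otimes \Q_2/\Z_2$ is killed by $2$, so it is zero. Hence
$B$ is generated by $2B$ and its $2$-primary torsion subgroup.

A $2$-primary torsion element of $B$ has the form $\delta_n(y)$, where
$n \ge 4$ is a power of $2$ and $y \in H^{i-1,i+2}(F; \Z/n)$. We have
$F(\mu_n) = E$. By Lemma~\ref{lem:Generate}, it is enough to consider two kinds
of classes $y$.

The first kind is $\Tr_{E/F}(c\, v)$ with $c \in H^{0,3}(E; \Z/n)$. Such a class
is the reduction of a class modulo $2n$, because $c$ is. So $\delta_n(y) \in 2B$
by \eqref{eqn:Reduction}.

The second kind is $c\, m$ with $c \in H^{0,3}(F; \Z/n)$. The involution of
$E/F$ acts by $-1$ on $\mu_n^{\otimes 3}$, so $c$ is either zero or the image of
$\tau^3$ under $\Z/2 \subset \Z/n$. In the latter case $\delta_n(y) = e_3 m$,
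whose reduction modulo $2$ is $\tau^2\rho m$.

It follows that $r_2(B) \subseteq \tau^2\rho K^M_{i-1}(F)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Kernel}]
If $F$ has positive characteristic or contains $\sqrt{-1}$, then $\lambda_n$ is
injective by Theorem~\ref{thm:Split}. In the second case,
$\rho^3 = 2\{\sqrt{-1}\}\rho^2 = 0$, so \eqref{eqn:Kernel} and (3) hold as
well. We may thus assume that $F$ has characteristic zero and does not contain
$\sqrt{-1}$.

By \eqref{eqn:LES} and \eqref{eqn:Detect}, the kernel of $\beta$ meets the image
of $\beta$ trivially. Hence $\Ker(\beta^s) = \Ker(\beta)$ for all $s \ge 1$. In
bidegree $(n,n)$, this gives
\[
\Ker(\lambda_n) = \partial H^{n-3,n-1}(F).
\]
This group consists of $2$-primary torsion, and so does $\rho^3 K^M_{n-3}(F)$.
An identity between elements of these groups can therefore be checked after
localizing at $2$.

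Let $x \in H^{n-3,n-1}(F)$, and let $m \in K^M_{n-3}(F)$ be any element with
$r_2(x) = \tau^2 m$. The elements $m$ which arise in this way form the group
$D_{n-3}(F)$. By Proposition~\ref{prop:Boundary} and Lemma~\ref{lem:gamma},
there is $m_1 \in K^M_{n-4}(F)$ such that
\[
\partial x = \rho^3(m + \rho m_1), \qquad \partial(x - e_3m_1) = \rho^3 m.
\]
By \eqref{eqn:e}, we have $\rho m_1 \in D_{n-3}(F)$. So the first equation shows
that $\Ker(\lambda_n) \subseteq \rho^3D_{n-3}(F)$. The second equation gives the
reverse inclusion. This proves \eqref{eqn:Kernel}.

Assertion (1) follows from $2\rho = 0$. Under the hypothesis of (2), we have
$\rho^2 \in 2K^M_2(F)$ and hence $\rho^3 = 0$. Assertion (3) follows from
\eqref{eqn:Kernel} and Lemma~\ref{lem:Real}.
\end{proof}

\begin{remk}\label{remk:Number}
For a number field $F$ with $r_1$ real places, one has
$K^M_4(F) \simeq (\Z/2)^{r_1}$. Formula \eqref{eqn:Kernel} identifies
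$\Ker(\lambda_4)$ with the image of the signature map
$H^1(F, \Z(3)) \to (\Z/2)^{r_1}$; compare \cite{RW}. This image can be larger
than the subgroup generated by $\rho^4$. For example, $K_4(\Z[\sqrt{2}])$ has odd
order by \cite{RO}, so $\lambda_4$ kills the symbol $\{-1,-1,-1,1+\sqrt{2}\}$,
which is non-zero at exactly one real place. Thus the hypothesis in
Theorem~\ref{thm:Kernel}(3) cannot be omitted.
\end{remk}

\begin{thebibliography}{99}

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, {\sl La
$R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 10}
(1977), 175--229.

\bibitem{CTSch} J.-L. Colliot-Th\'el\`ene, S. Schreieder, {\sl Divisibility
phenomena in motivic Bloch--Ogus theory}, arXiv:2605.22494 (2026).

\bibitem{EM} S. Endo, T. Miyata, {\sl On a classification of the function
fields of algebraic tori}, Nagoya Math. J. {\bf 56} (1975), 85--104.

\bibitem{FS} E. Friedlander, A. Suslin, {\sl The spectral sequence relating
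algebraic $K$-theory to motivic cohomology}, Ann. Sci. \'Ecole Norm. Sup. (4)
{\bf 35} (2002), 773--875.

\bibitem{GL} T. Geisser, M. Levine, {\sl The $K$-theory of fields in
characteristic $p$}, Invent. Math. {\bf 139} (2000), 459--493.

\bibitem{GS} H. Gillet, C. Soul\'e, {\sl Filtrations on higher algebraic
$K$-theory}, in Algebraic $K$-theory (Seattle, 1997), Proc. Sympos. Pure Math.
{\bf 67}, Amer. Math. Soc., 1999, 89--148.

\bibitem{Kahn} B. Kahn, {\sl $K$-theory of semi-local rings with finite
coefficients and \'etale cohomology}, $K$-Theory {\bf 25} (2002), 99--138.

\bibitem{Kaplansky} I. Kaplansky, {\sl Infinite abelian groups}, revised
edition, University of Michigan Press, 1969.

\bibitem{Kerz} M. Kerz, {\sl The Gersten conjecture for Milnor $K$-theory},
Invent. Math. {\bf 175} (2009), 1--33.

\bibitem{Levine} M. Levine, {\sl The homotopy coniveau tower}, J. Topol.
{\bf 1} (2008), 217--267.

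\bibitem{Morel} F. Morel, {\sl $\mathbb{A}^1$-algebraic topology over a field},
Lecture Notes in Math. {\bf 2052}, Springer, 2012.

\bibitem{NS} Yu. Nesterenko, A. Suslin, {\sl Homology of the general linear
group over a local ring, and Milnor's $K$-theory}, Math. USSR-Izv. {\bf 34}
(1990), 121--145.

\bibitem{Oka} S. Oka, {\sl Multiplications on the Moore spectrum}, Mem. Fac.
Sci. Kyushu Univ. Ser. A {\bf 38} (1984), 257--276.

\bibitem{Riou} J. Riou, {\sl Algebraic $K$-theory, $\mathbb{A}^1$-homotopy and
Riemann--Roch theorems}, J. Topol. {\bf 3} (2010), 229--264.

\bibitem{RO} J. Rognes, P. A. {\O}stv{\ae}r, {\sl Two-primary algebraic
$K$-theory of two-regular number fields}, Math. Z. {\bf 233} (2000), 251--263.

\bibitem{RW} J. Rognes, C. Weibel, {\sl Two-primary algebraic $K$-theory of
rings of integers in number fields}, J. Amer. Math. Soc. {\bf 13} (2000),
1--54.

\bibitem{RoO} O. R\"ondigs, P. A. {\O}stv{\ae}r, {\sl Slices of hermitian
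$K$-theory and Milnor's conjecture on quadratic forms}, Geom. Topol. {\bf 20}
(2016), 1157--1212.

\bibitem{Soule} C. Soul\'e, {\sl $K$-th\'eorie des anneaux d'entiers de corps de
nombres et cohomologie \'etale}, Invent. Math. {\bf 55} (1979), 251--295.

\bibitem{Suslin1} A. Suslin, {\sl Homology of $GL_n$, characteristic classes
and Milnor $K$-theory}, in Lecture Notes in Math. {\bf 1046}, Springer, 1984,
357--375.

\bibitem{Suslin2} A. Suslin, {\sl On the $K$-theory of local fields}, J. Pure
Appl. Algebra {\bf 34} (1984), 301--318.

\bibitem{Totaro} B. Totaro, {\sl Milnor $K$-theory is the simplest part of
algebraic $K$-theory}, $K$-Theory {\bf 6} (1992), 177--189.

\bibitem{Voev1} V. Voevodsky, {\sl Motivic cohomology with
$\Z/2$-coefficients}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 98} (2003),
59--104.

\bibitem{Voev2} V. Voevodsky, {\sl On motivic cohomology with
$\Z/l$-coefficients}, Ann. of Math. (2) {\bf 174} (2011), 401--438.

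\bibitem{Weibel} C. Weibel, {\sl The $K$-book: an introduction to algebraic
$K$-theory}, Grad. Stud. Math. {\bf 145}, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
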